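# A C\*-algebra with the Operator Approximation Property whose Tensor Square fails the Approximation Property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a simple C\*-algebra that has the operator approximation property and the metric approximation property, but whose minimal tensor square fails Grothendieck's approximation property. We also determine the C\*-algebras whose minimal tensor product with every operator space with the operator approximation property again has that property.

## Introduction and Preliminaries

Grothendieck's approximation property, or AP, asks of a Banach space $X$ that for every compact set $\mathcal C\subset X$ and every $\epsilon>0$, some finite rank operator $T$ on $X$ satisfy $\|Tx-x\|<\epsilon$ on $\mathcal C$. If $T$ can always be taken to be a contraction, $X$ has the metric approximation property, or MAP. Enflo [E] found the first space without the AP. Among C\*-algebras, Haagerup [H] proved that the reduced algebras of free groups have the MAP, and Szankowski [S] proved that $B(\ell_2)$ fails the AP. Recently de Laat [L] showed that the exact algebra $C_r^*(SL_3(\mathbb Z))$ fails it too.

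The operator approximation property, or OAP, is the matricial version of the AP introduced by Effros and Ruan [ER1]. The AP passes to injective tensor products of Banach spaces. Likewise nuclearity, the completely bounded approximation property and the strong OAP pass to minimal tensor products. For the OAP itself this is known when one of the two factors has the strong OAP. Not every case is covered, because Kirchberg [K2] constructed a non-exact C\*-algebra that has the OAP but not the strong OAP. To our knowledge it has remained open whether the OAP passes to minimal tensor products, either for C\*-algebras or for operator spaces.

We show that it does not. There is a simple C\*-algebra with the OAP and the MAP whose tensor square does not even have the AP (Corollary 2). Moreover, the known case cannot be enlarged: *every* non-exact C\*-algebra has a tensor product with some operator space with the OAP that fails the AP (Theorem 5).

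The two factors in our first construction are extensions of the kind that Haagerup and Thorbjørnsen [HT] obtained from random matrices (see also [P2]). As in Wassermann's examples [W], a spectral gap produces a projection in their tensor product. We place an arbitrary separable algebra of block diagonal matrices in one factor. Fell's absorption principle removes it from the quotient, while the projection recovers it in the tensor product. The second construction uses Kirchberg's Fubini theorem [K1] and the duality between exactness and lifting from Pisier's paper [P1].

An operator space is a closed subspace of some $B(H)$. We write $\otimes$ for the minimal tensor product and $K$ for the compact operators on $\ell_2$. A completely bounded map $T$ and its amplifications $\mathrm{id}\otimes T$ are often denoted by the same letter. If $E$ is finite dimensional, its operator space dual satisfies $E\otimes X=CB(E^*,X)$ isometrically. An operator space has the CCAP if its identity is a pointwise limit of finite rank complete contractions. De Cannière and Haagerup [DH] proved this for the reduced C\*-algebras of free groups.

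We write $\prod M_{d_n}$ and $\bigoplus M_{d_n}$ for the $\ell_\infty$-sum and the $c_0$-sum of matrix algebras, and $x^{(n)}$ for the $n$th coordinate of $x$. Taking upper left corners embeds $B(\ell_2)$, and hence every separable operator space, completely isometrically in $\prod M_n$. Background material can be found in [BO] and [ER2].

An operator space $V$ has the OAP if for every $u\in K\otimes V$ and $\epsilon>0$ there is a finite rank operator $T$ on $V$ with $\|Tu-u\|<\epsilon$. Using block diagonal matrices, one can then treat finitely many $u$ at once. The OAP implies the AP. If $K$ may be replaced by an arbitrary operator space, $V$ has the strong OAP. A C\*-algebra has the strong OAP if and only if it is exact and has the OAP [HK, Theorem 2.2].

The known case mentioned above is short. Suppose that $V$ has the strong OAP, that $W$ has the OAP, and that $u\in V\otimes K\otimes W$. A finite rank operator $T$ on $V$ carries $u$ to a nearby finite sum $\sum_j v_j\otimes u_j$ with $u_j\in K\otimes W$. If a finite rank operator $T'$ on $W$ nearly fixes all the $u_j$, then $T\otimes T'$ nearly fixes $u$.

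To show that a tensor product fails the AP, we use the following consequence of [S].

**Szankowski's Criterion.** *There is a separable operator space $S_0$ such that no operator space containing a completely isometric copy of $S_0$ has the AP.*

Indeed, choose a compact set $\mathcal C\subset B(\ell_2)$ and $\epsilon>0$ that witness the failure of the AP, and let $S_0$ be the closed span of $\mathcal C$. Let $j:S_0\to V$ be a complete isometry. By Wittstock's theorem, $j^{-1}$ extends to a complete contraction $\theta:V\to B(\ell_2)$. If a finite rank operator $T$ on $V$ were within $\epsilon$ of the identity on $j(\mathcal C)$, then $\theta Tj$ would be within $\epsilon$ of the identity on $\mathcal C$. By the Hahn–Banach theorem, $\theta Tj$ extends to a finite rank operator on $B(\ell_2)$. This contradicts the choice of $\mathcal C$.

## The Construction

Let $F$ be the free group on the generators $a,b,t_1,t_2,\dots$, and let $\lambda$ be its left regular representation. Let $D$ be a separable C\*-subalgebra of $\prod M_{k_n}$ that contains the unit and $\bigoplus M_{k_n}$. Fix unitaries $u_1,u_2,\dots$ that generate $D$, and define representations $\sigma_n:F\to U(k_n)$ by

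$$\sigma_n(a)=\sigma_n(b)=1,\qquad \sigma_n(t_i)=u_i^{(n)}.$$

Suppose that we are given representations $\rho_m:F\to U(N_m)$ and integers $m(1)<m(2)<\cdots$. With a bar denoting entrywise complex conjugation, put

$$\pi(g)=\bigl(\sigma_n(g)\otimes\rho_{m(n)}(g)\bigr)_n,\qquad \pi'(g)=\bigl(\bar\rho_m(g)\bigr)_m .$$

We define $A$ to be the C\*-algebra generated by $\pi(F)$ and $J_A=\bigoplus_n M_{k_n}\otimes M_{N_{m(n)}}$. We define $B$ to be the C\*-algebra generated by $\pi'(F)$ and $J_B=\bigoplus_m M_{N_m}$. Both are separable and unital, and

$$A\otimes B\subset\prod_{n,m}M_{k_n}\otimes M_{N_{m(n)}}\otimes M_{N_m}.$$

Let $p_m\in M_{N_m}\otimes M_{N_m}$ be the projection onto the unit vector $N_m^{-1/2}\sum_i e_i\otimes e_i$. This vector is fixed by $\rho_m\otimes\bar\rho_m$. If $\operatorname{tr}$ is the normalized trace, then

$$p_m(v\otimes\bar w)p_m=\operatorname{tr}(vw^*)\,p_m,\qquad v,w\in M_{N_m}.\tag{1}$$

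For $x\in\prod M_{k_n}$, let $\hat x$ be the element whose $(n,m)$ coordinate is $x^{(n)}\otimes p_m$ if $m=m(n)$, and $0$ otherwise. The map $x\mapsto\hat x$ is an injective $*$-homomorphism. Put $p=\hat 1$.

**Theorem 1.** *The representations $\rho_m$ can be chosen independently of $D$, and then the integers $m(n)$ can be chosen, so that:*

*(i) $p\in A\otimes B$,*

*(ii) $p(A\otimes B)p=\{\hat x:x\in D\}$, and*

*(iii) $A$ and $B$ have the OAP, and $M_k(A)$ and $M_k(B)$ have the MAP for every $k$.*

In particular, take $k_n=n$ and let $D$ contain $S_0$. Then $A\otimes B$ contains $S_0$ completely isometrically, so it fails the AP. We will also deduce the following.

**Corollary 2.** *There is a simple, separable, unital C\*-algebra $C$ with the OAP and the MAP such that $C\otimes C$ does not have the AP.*

The representations come from two theorems on random unitaries. Let $h=\frac14(a+a^{-1}+b+b^{-1})\in\mathbb C[F]$. By Kesten's formula, $\|\lambda(h)\|=\sqrt3/2<9/10$.

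**Lemma 3.** *There are representations $\rho_m:F\to U(N_m)$ such that:*

*(a) $\|(\sigma\otimes\rho_m)(f)\|\to\|\lambda(f)\|$ for every $f\in\mathbb C[F]$ and every finite dimensional unitary representation $\sigma$ of $F$,*

*(b) $\operatorname{tr}\rho_m(g)\to0$ for every $g\ne e$,*

*(c) $\|(\rho_m\otimes\bar\rho_m)(h)-p_m\|\le 9/10$ for every $m$, and*

*(d) $\|(\rho_l\otimes\bar\rho_m)(h)\|\le9/10$ whenever $l\neq m$.*

**Proof.** Let $\omega_N$ send the generators of $F$ to independent Haar distributed elements of $U(N)$. Collins and Male [CM] proved that, almost surely, $\operatorname{tr}\omega_N(g)\to0$ for $g\ne e$ and

$$\Bigl\|\sum_g c_g\otimes\omega_N(g)\Bigr\|\longrightarrow\Bigl\|\sum_g c_g\otimes\lambda(g)\Bigr\|$$

for every $k$ and every finitely supported family $c_g\in M_k$. A single event of probability one serves for all these families, since it suffices to consider rational coefficients. Take $c_g=f(g)\sigma(g)$. By Fell's absorption principle, $\sigma\otimes\lambda$ is a multiple of $\lambda$. This gives (a) and (b).

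By Hastings [Ha], or by the more general theorem of Bordenave and Collins [BC], the norm of $(\omega_N\otimes\bar\omega_N)(h)$ on the orthogonal complement of $\sum_i e_i\otimes e_i$ tends to $\sqrt3/2$ in probability. Along a subsequence it converges almost surely. So we can fix a sequence that satisfies (a), (b) and (c).

These three properties pass to subsequences. Applying (a) with $\sigma=\bar\rho_l$ and $f=h$, we choose a subsequence inductively so that $\|(\bar\rho_l\otimes\rho_m)(h)\|\le9/10$ for $l<m$. Complex conjugation gives (d) for $l<m$, and exchanging the two factors gives it for $l>m$. $\square$

Fix these $\rho_m$. Enumerate as $f_1,f_2,\dots$ the elements of $\mathbb C[F]$ with coefficients in $\mathbb Q+i\mathbb Q$. By (a), we can choose $m(1)<m(2)<\cdots$ so that

$$\Bigl|\,\|(\sigma_n\otimes\rho_{m(n)})(f_j)\|-\|\lambda(f_j)\|\,\Bigr|\le\frac1n\qquad\text{for }j\le n.\tag{2}$$

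We now verify the three conditions of Theorem 1.

**Condition (i)**

Consider the element

$$\Delta=\frac14\sum_{s\in\{a,a^{-1},b,b^{-1}\}}\pi(s)\otimes\pi'(s)\in A\otimes B.$$

Since $\sigma_n(a)=\sigma_n(b)=1$, its $(n,m)$ coordinate is $1\otimes(\rho_{m(n)}\otimes\bar\rho_m)(h)$. Hence $\Delta p=p\Delta=p$. By (c) and (d), $\|\Delta-p\|\le9/10$. It follows that $\Delta^r-p=(\Delta-p)^r\to0$ in norm, so $p\in A\otimes B$.

**Condition (ii)**

Each $p_m$ has rank one, so every element of $p(A\otimes B)p$ has the form $\hat x$. The tensors $y\otimes y'$, where $y$ is finitely supported or lies in $\pi(F)$, and $y'$ is finitely supported or lies in $\pi'(F)$, span a dense subspace of $A\otimes B$. Write $p(y\otimes y')p=\hat x$.

If $y$ or $y'$ is finitely supported, then so is $x$, and $x\in D$. If $y=\pi(g)$ and $y'=\pi'(g')$, then (1) gives

$$x^{(n)}=\operatorname{tr}\bigl(\rho_{m(n)}(gg'^{-1})\bigr)\,\sigma_n(g).$$

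When $g\ne g'$, (b) shows that $x\in\bigoplus M_{k_n}\subset D$. When $g=g'$, the element $x=(\sigma_n(g))_n$ is a word in the $u_i$ and their adjoints, so again $x\in D$.

This proves one inclusion. Taking $g=g'=t_i$, we see that the C\*-algebra $p(A\otimes B)p$ contains every $\hat u_i$. This proves the other.

**Condition (iii)**

By (2) and density, the norm of $\pi(f)$ in $A/J_A$ is $\|\lambda(f)\|$ for every $f\in\mathbb C[F]$. Thus $A/J_A\cong C_r^*(F)$. By (a) with $\sigma$ trivial,

$$\|\bar\rho_m(f)\|=\|\rho_m(\bar f)\|\to\|\lambda(\bar f)\|=\|\lambda(f)\|,$$

where $\bar f$ has the conjugate coefficients. Thus $B/J_B\cong C^*_r(F)$ as well. Both quotients have the CCAP.

The next lemma finishes the argument. Its OAP part is a version of Kirchberg's observation that the OAP passes to extensions, and its MAP part is a standard $M$-ideal argument. We state it in the generality needed for Theorem 5.

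**Lemma 4.** *Let $M=\prod M_{d_n}$ and $J=\bigoplus M_{d_n}$, and let $q:M\to M/J$ be the quotient map. Let $Q$ be an operator space with the CCAP, and let $\Theta:Q\to M/J$ be a complete contraction. Then*

$$W=\{(y,g)\in M\oplus_\infty Q:\ q(y)=\Theta(g)\}$$

*has the OAP, and $M_k(W)$ has the MAP for every $k$.*

If $Q=A/J_A$ and $\Theta$ is the inclusion, then $y\mapsto(y,q(y))$ identifies $A$ with $W$. The same applies to $B$. So Condition (iii) follows, and Theorem 1 is reduced to Lemma 4.

**Proof of Lemma 4.** Let $\kappa:W\to Q$ be the second coordinate map, which is onto. Put

$$P_n(y,g)=\bigl((y^{(1)},\dots,y^{(n)},0,\dots),0\bigr),\qquad R_n=I-P_n.$$

These are completely contractive projections on $W$, and $P_n$ has finite rank. For $w=(y,g)\in M_k(W)$ we have $\|w\|=\max(\|P_nw\|,\|R_nw\|)$. Moreover, $\|R_nw\|$ decreases to $\max(\|q(y)\|,\|g\|)=\|g\|$. By density,

$$\lim_n\|R_nw\|=\|\kappa w\|\qquad\text{for every }w\in K\otimes W.\tag{3}$$

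Let $U$ be a finite rank complete contraction on $Q$. Choose a linear map $\Lambda:U(Q)\to W$ with $\kappa\Lambda=\mathrm{id}$, and define finite rank operators on $W$ by

$$T_n=P_n+R_n\Lambda U\kappa .$$

Then $w-T_nw=R_n(w-\Lambda U\kappa w)$. So (3) gives

$$\lim_n\|w-T_nw\|=\|\kappa w-U\kappa w\|\qquad\text{for every }w\in K\otimes W.\tag{4}$$

Since $Q$ has the CCAP, we can choose $U$ to make the right side arbitrarily small for any finite set of $w$. Hence $W$ has the OAP.

Now fix $k$. On the unit sphere of the finite dimensional space $M_k(U(Q))$, the continuous functions $g\mapsto\|R_n\Lambda g\|$ decrease to $1$. By Dini's theorem they do so uniformly. For $w\in M_k(W)$ we have

$$\|T_nw\|=\max\bigl(\|P_nw\|,\|R_n\Lambda U\kappa w\|\bigr).$$

Therefore $\limsup_n\|\mathrm{id}_{M_k}\otimes T_n\|\le1$. After rescaling, (4) shows that the identity of $M_k(W)$ is a pointwise limit of finite rank contractions. Such convergence is uniform on compact sets, so $M_k(W)$ has the MAP. $\square$

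**Proof of Corollary 2.** We use an inductive limit of the type introduced by Dadarlat [D]. Take $A$ and $B$ from Theorem 1 with $S_0\subset D$, and put $C_0=A\oplus B$. By (iii), every $M_r(C_0)$ has the OAP and the MAP.

The coordinate maps are finite dimensional representations that separate the points of $C_0$. List them as $\tau_0,\tau_1,\dots$, each one infinitely often. Put $r_0=1$, $r_{n+1}=r_n(1+\dim\tau_n)$ and $C_n=M_{r_n}(C_0)$. Let $C$ be the inductive limit of the unital embeddings

$$\phi_n:C_n\to C_{n+1},\qquad \phi_n(x)=\operatorname{diag}\bigl(x,\ (\mathrm{id}\otimes\tau_n)(x)\otimes1_{C_0}\bigr).$$

Compression to the upper left corner is a completely contractive left inverse of $\phi_n$. Composing these compressions gives completely contractive projections $\Psi_n$ from $C$ onto $C_n$. They converge pointwise to the identity on $C$, and hence on $K\otimes C$. Composing $\Psi_n$ with finite rank operators on $C_n$ shows that $C$ has the OAP and the MAP.

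A nonzero closed ideal of $C$ contains a nonzero element $x$ of some $C_n$. Choose $m\ge n$ with $(\mathrm{id}\otimes\tau_m)(x)\ne0$. Since $x$ is a corner of its image in $C_m$, its image in $C_{m+1}$ has a nonzero scalar matrix as a corner. Such an element generates $C_{m+1}$ as an ideal. Thus $C$ is simple.

Finally, $C\otimes C\supset C_0\otimes C_0\supset A\otimes B$ contains $S_0$ completely isometrically, so it fails the AP. $\square$

## Non-exact Algebras

In this section $A$ denotes an arbitrary C\*-algebra.

**Theorem 5.** *Suppose that $A$ is not exact. For every separable operator space $S$ there is a separable operator space $W$, with the OAP and the MAP, such that $S$ embeds completely isometrically in $A\otimes W$. In particular, $W$ can be chosen so that $A\otimes W$ fails the AP.*

**Corollary 6.** *The tensor product $A\otimes W$ has the OAP for every operator space $W$ with the OAP if and only if $A$ is exact and has the OAP.*

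Indeed, if $A$ is exact and has the OAP, then it has the strong OAP, and we are in the known case. Conversely, taking $W=\mathbb C$ shows that $A$ has the OAP, and Theorem 5 shows that $A$ is exact.

The *slices* of $z\in A\otimes X$ are the elements $(\varphi\otimes\mathrm{id})(z)\in X$ with $\varphi\in A^*$. If all its slices vanish, then $z=0$. Kirchberg's Fubini theorem [K1] says that if $A$ is not exact, then some $z\in A\otimes B(\ell_2)$ has only compact slices but does not belong to $A\otimes K$. We need it in the following form.

**Lemma 7.** *If $A$ is not exact, there are integers $d_n$ and an element $z\in A\otimes\prod M_{d_n}$ such that $\|z^{(n)}\|=1$ for every $n$, and all the slices of $z$ lie in $\bigoplus M_{d_n}$.*

**Proof of Theorem 5.** Take $z$ from Lemma 7, and regard $S$ as a subspace of $\prod M_n$. Put $M=\prod M_{d_n}\otimes M_n$ and $J=\bigoplus M_{d_n}\otimes M_n$, and let $q:M\to M/J$ be the quotient map. For $x\in S$, the map $y\mapsto(y^{(n)}\otimes x^{(n)})_n$ is completely bounded from $\prod M_{d_n}$ to $M$, and it sends $\bigoplus M_{d_n}$ into $J$. Applying it to $z$ gives an element

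$$j(x)=\bigl(z^{(n)}\otimes x^{(n)}\bigr)_n\in A\otimes M$$

whose slices lie in $J$. Hence $(\mathrm{id}\otimes q)j(x)=0$. The map $j$ is a complete isometry, because for $x\in M_r(S)$,

$$\|j(x)\|=\sup_n\|z^{(n)}\|\,\|x^{(n)}\|=\|x\|.$$

Let $(x_k)_{k\ge1}$ be a sequence in which every point of a countable dense subset of $S$ occurs infinitely often. For each $k$ choose a finite sum $v_k=\sum_i a_{k,i}\otimes y_{k,i}\in A\otimes M$ such that

$$\|v_k-j(x_k)\|\le4^{-k}.$$

We may assume that $(a_{k,i})_i$ is a basis of a finite dimensional subspace $E_k\subset A$. Let $(\varphi_{k,i})_i$ be the dual basis. Define $\Theta_k:E_k^*\to M/J$ by $\Theta_k(\varphi_{k,i})=q(y_{k,i})$. The duality $E_k\otimes X=CB(E_k^*,X)$ gives

$$\|\Theta_k\|_{cb}=\|(\mathrm{id}\otimes q)v_k\|\le4^{-k},\qquad \Bigl\|\sum_i a_{k,i}\otimes\varphi_{k,i}\Bigr\|=\|\mathrm{id}_{E_k^*}\|_{cb}\le1.\tag{5}$$

Let $Q$ be the $c_0$-sum of the operator spaces $E_k^*$. It has the CCAP. By (5), the formula

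$$\Theta\bigl((g_k)_k\bigr)=\sum_{k\ge1}2^k\,\Theta_k(g_k)$$

defines a complete contraction from $Q$ to $M/J$. Let $W\subset M\oplus_\infty Q$ be the space of Lemma 4. It has the OAP and the MAP, and it is separable because $J$ and $Q$ are.

Since $\Theta(2^{-k}\varphi_{k,i})=q(y_{k,i})$, the pair $(y_{k,i},2^{-k}\varphi_{k,i})$ belongs to $W$. Hence $A\otimes W$ contains

$$\sum_i a_{k,i}\otimes\bigl(y_{k,i},2^{-k}\varphi_{k,i}\bigr)=\Bigl(v_k,\ 2^{-k}\sum_i a_{k,i}\otimes\varphi_{k,i}\Bigr),$$

which we view in $(A\otimes M)\oplus_\infty(A\otimes Q)$. By (5), this element is within $2^{-k}$ of $(j(x_k),0)$. Every point of our dense set equals $x_k$ for arbitrarily large $k$, and $A\otimes W$ is closed. Therefore $(j(x),0)\in A\otimes W$ for every $x\in S$. This is the required embedding. Taking $S=S_0$ gives the last assertion. $\square$

It remains to derive Lemma 7 from Kirchberg's theorem.

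**Proof of Lemma 7.** Let $z_0\in A\otimes B(\ell_2)$ have only compact slices and lie at distance $\delta>0$ from $A\otimes K$. Let $e_n$ be the projection onto the first $n$ coordinates of $\ell_2$, acting on the second tensor factor. Since $e_nz_0e_n\in A\otimes K$,

$$\delta\le\|z_0-e_nz_0e_n\|\le\|(1-e_n)z_0\|+\|z_0(1-e_n)\|.$$

Both terms on the right decrease with $n$, so one of them is at least $\delta/2$ for all $n$. Replacing $z_0$ by $z_0^*$ if necessary, we may assume that it is the first. Since $e_d\to1$ strongly, there are $d_n>n$ such that

$$c_n=\|e_{d_n}(1-e_n)z_0e_{d_n}\|\ge\delta/4 .$$

The map

$$\theta:B(\ell_2)\to\prod M_{d_n},\qquad\theta(y)=\bigl(c_n^{-1}e_{d_n}(1-e_n)\,y\,e_{d_n}\bigr)_n,$$

is completely bounded and sends $K$ into $\bigoplus M_{d_n}$. The element $z=(\mathrm{id}\otimes\theta)(z_0)$ has the required properties. $\square$

When $A$ is the algebra $B$ of Theorem 1, a C\*-algebra can serve as $W$ in Theorem 5. We do not know whether this is so for every non-exact $A$.
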